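\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\g}{\mathfrak{g}}

\begin{document}
\title[Minimal sets of codimension one foliations]
{Minimal sets of codimension one foliations in dimension at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study holomorphic foliations of codimension one which have a minimal set without invariant transverse measure.
On a projective manifold, such a foliation comes from a surface or is transversely projective.
No positivity of the normal bundle is assumed.
\end{abstract}

\maketitle

\section{Introduction}
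Let $X$ be a complex manifold of dimension $n$.
Let $\F$ be a possibly singular holomorphic foliation of codimension one on $X$, with normal bundle $N$.
A \emph{minimal set} of $\F$ is a non-empty compact union of leaves $K$ which avoids the singular set and in which every leaf is dense.
For compact $X$, one exists exactly when some leaf does not accumulate on the singular set.
An \emph{invariant measure} on $K$ is a non-zero holonomy invariant transverse measure supported in $K$.
It amounts to a closed positive $(1,1)$-current on $K$ directed by $\F$.

For projective $X$, the foliation is called \emph{transversely projective} if there are rational $1$-forms $\theta_0,\theta_1,\theta_2$ such that $\theta_0$ defines $\F$ and
\[
d\theta_0=\theta_0\wedge\theta_1,\qquad d\theta_1=\theta_0\wedge\theta_2,\qquad d\theta_2=\theta_1\wedge\theta_2 .
\]
We prove the following structure theorem.

\begin{theorem}\label{theorem:1}
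Let $X$ be a projective manifold of dimension $n\ge3$, and let $\F$ be a holomorphic foliation of codimension one on $X$.
Assume that $\F$ has a minimal set without invariant measure.
Then $\F$ is transversely projective, or it is the pull-back of a foliation on a projective surface by a dominant rational map.
\end{theorem}

It comes from a theorem which involves only a neighborhood of the minimal set.
A \emph{transverse projective structure} on an open set is an atlas of holomorphic submersions which define $\F$ and differ by M\"obius maps.

\begin{theorem}\label{theorem:2}
Let $X$ be a K\"ahler manifold of dimension $n\ge 3$, not necessarily compact.
Let $K$ be a minimal set without invariant measure of a holomorphic foliation $\F$ of codimension one on $X$.
Then at least one of the following holds.
\begin{itemize}
\item[(a)] $\F$ has a transverse projective structure on a neighborhood of $K$.
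\item[(b)] There are a proper holomorphic submersion of an $n$-dimensional manifold $Y$ onto the bidisc, and a local biholomorphism $Y\to X$ which maps every fiber into a leaf and one fiber into $K$.
\end{itemize}
\end{theorem}

Our starting point is the principle that, for $n\ge3$, a compact set with pseudoconvex complement behaves like a hyperplane section if enough positivity is present.
Tiba \cite{Tib} proved Lefschetz theorems of this kind for supports of closed positive currents with ample class.
For unions of leaves, the principle has led to non-existence theorems.
Lins Neto \cite{LN} excluded minimal sets and real analytic Levi-flat hypersurfaces in ${\bf P}^n$, and Siu \cite{Siu} excluded smooth Levi-flat hypersurfaces (see the survey \cite{Sha}).
Ohsawa \cite{Ohs} excluded real analytic ones with Stein complement in compact K\"ahler manifolds.
Brunella \cite{Bru} conjectured that there is no minimal set when $N$ is ample, and Adachi and Brinkschulte \cite{AB} proved this.

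Without positivity, minimal sets do exist.
Some occur on surfaces and can be pulled back.
For another example, let $\Gamma\subset\mathrm{PSL}_2(\R)^m$ ($m\ge2$) be a torsion-free irreducible cocompact lattice, acting on ${\bf P}^1$ through the first factor.
The horizontal foliation of $\Gamma\backslash(\mathbb H^m\times{\bf P}^1)$ has the minimal set $\Gamma\backslash(\mathbb H^m\times{\bf P}^1(\R))$, which has no invariant measure.
Its general leaf contains no compact curve, so it does not come from a surface.

The alternative in Theorem~\ref{theorem:1} is conjectured to hold for all foliations of codimension one (see \cite{CLLPT}).
Transversely projective foliations were classified by Loray, Pereira and Touzet \cite{LPT1}, building on work of Corlette and Simpson \cite{CS}.
With their theorem we see that surfaces and polydisc quotients are the only sources of examples.

\begin{corollary}\label{corollary:1}
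Let $X,\F$ be as in Theorem~\ref{theorem:1}.
Then $\F$ is the pull-back by a rational map either of a foliation on a surface, or of a tautological Riccati foliation over a polydisc Shimura modular orbifold.
\end{corollary}

In the theorem of \cite{AB}, ampleness can be replaced by a condition along the leaves of $K$ alone.

\begin{corollary}\label{corollary:2}
Let $K$ be a minimal set of a foliation of codimension one on a projective manifold of dimension $n\ge3$.
Let $\Theta$ be the curvature along the leaves of a smooth hermitian metric of $N$.
If $\Theta$ has at least two positive eigenvalues at every point of $K$, then $K$ has an invariant measure.
Moreover, $\Theta$ cannot be positive definite at every point of $K$.
\end{corollary}

\begin{corollary}\label{corollary:3}
Let $K$ be a compact real analytic Levi-flat hypersurface in a K\"ahler manifold of dimension $n\ge3$, with dense leaves and without invariant measure.
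Then the Levi foliation has a transverse projective structure, or $K$ contains a compact analytic set of dimension $n-2$.
\end{corollary}

We do not classify the minimal sets which have an invariant measure, nor those on surfaces.

The proof runs as follows.
By a theorem of Deroin and Kleptsyn \cite{DK}, holonomy contracts along almost every Brownian path in a leaf.
Each such path determines a germ of transverse affine structure (Section~3).
In Section~4 we show that the law of this germ depends pluriharmonically on the starting point, and locally on only one complex variable.
The integrations by parts used there go back to Gromov \cite{Gro} (see also \cite{NR}).
We have no energy bound on a single leaf, so we carry them out on a jet bundle over $K$, which does have an invariant transverse measure.
In Section~5 we show that a generic level set of the law is compact, unless the foliation has transverse infinitesimal symmetries.
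Section~6 completes the proofs.

\section{Preliminaries}
In Sections~2--5, $X,\F,K$ are as in Theorem~\ref{theorem:2}, and $\omega$ is the K\"ahler form.
The operators $d,\partial,\overline\partial$, the Laplacian $\Delta$ and the volume $dV$ are taken along the leaves.

A flow box is a chart $P\times D$ with coordinates $(z,w)$, where $P\subset\C^{n-1}$ is a polydisc, $D\subset\C$ is a disc and $\F=\{dw=0\}$.
In it, $K=P\times T$ with $T\subset D$ closed.
We cover $K$ by relatively compact parts of finitely many flow boxes, and we measure transverse discs and maps in their coordinates.
Since $K$ is minimal and is not a compact leaf, we have:
\begin{equation}\label{eq:discrete}
\text{a closed, transversely discrete union of leaves of $K$ is empty.}
\end{equation}
In particular, $T$ has no isolated point.

Write a hermitian metric of $N$ as $\|\partial/\partial w\|=e^{-\phi}$.
A change of flow box adds to $\phi$ a function of $w$, so $d\phi$ and $\Delta\phi$ are globally defined.
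The holonomy $h$ along a path $\gamma$ satisfies $\|h'\|=\exp(-\int_\gamma d\phi)$.

A probability measure $m$ on $K$ is \emph{harmonic} if $\int\Delta f\,dm=0$ for all smooth $f$.
Its Lyapunov exponent is $-\int\Delta\phi\,dm$ (see \cite{Can}).
We use Theorem~B of \cite{DK}:
\emph{on a minimal set of a transversely conformal foliation without invariant measure, the harmonic measure is unique and its Lyapunov exponent is negative.}
This theorem involves the foliation only near the minimal set.

\begin{lemma}\label{lemma:1}
There is a smooth hermitian metric of $N$ with $\Delta\phi>0$ on $K$.
\end{lemma}
\begin{proof}
Otherwise the affine space $\{\Delta(\phi+f)|_K\mid f\in C^\infty(X)\}$ misses the open cone of positive functions in $C(K)$.
The Hahn--Banach theorem then gives a harmonic measure $m$ with $\int\Delta\phi\,dm\le0$.
This contradicts the theorem just quoted.
\end{proof}

We fix this metric.
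As $d\phi$ is bounded, there are $\sigma,c>0$ such that
\begin{equation}\label{eq:super}
\Delta e^{-\kappa\phi}\le-c\,e^{-\kappa\phi}\quad\text{on }K\qquad(\sigma\le\kappa\le2\sigma).
\end{equation}
Near $K$, choose a hermitian metric of $X$ which induces $\omega$ on the leaves and the chosen metric on $N$.
Let $\delta$ be the distance to $K$, and let $\delta_s$ be the distance to the plaque $P\times\{s\}$.
Then $\delta_s^2$ is smooth near the plaque, and
\begin{equation}\label{eq:dist}
\delta_s^2=e^{-2\phi(z,s)}|w-s|^2+O(|w-s|^3).
\end{equation}
Hence $\delta=(1+o(1))e^{-\phi}\,\mathrm{dist}(w,T)$ as we approach $K$.

The next lemma is a version of the construction of Patterson and Sullivan (\cite{Pat}, \cite{Sul}).

\begin{lemma}\label{lemma:2}
There are $\alpha\in[0,2]$ and Radon measures $\mu$ on the transversals, with support $T$, such that $\mu(h(E))=\int_E|h'|^\alpha d\mu$ for every holonomy map $h$ and every Borel subset $E$ of its domain.
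\end{lemma}
\begin{proof}
If $K$ has positive volume, take $\alpha=2$ and the area measure on $T$.

Otherwise, fix a small neighborhood $U$ of $K$.
Let $\kappa_0$ be the supremum of those $\kappa$ for which $\delta^{-\kappa}$ is integrable on $U$.
Since $\delta\le\delta_s$ for $s\in T$, we have $0\le\kappa_0\le2$.
As in Lemma~3.1 of \cite{Pat}, choose a positive non-decreasing function $H$ such that $H(t+1)/H(t)\to1$ as $t\to\infty$ and $H(-\log\delta)\delta^{-\kappa_0}$ is not integrable.
For $\kappa<\kappa_0$, let $m_\kappa$ be the probability measure on $U$ with density proportional to $H(-\log\delta)\delta^{-\kappa}$.
Along a sequence $\kappa\uparrow\kappa_0$, these measures converge to a probability measure $m$ on $K$.

In a flow box, the volume of $X$ is $e^{-2\phi}dV$ times the area in $w$.
So $m_\kappa=(1+o(1))e^{(\kappa-2)\phi}\,dV\,d\mu_\kappa(w)$ for some measure $\mu_\kappa$, where $o(1)$ tends to $0$ at $K$ uniformly in $\kappa$.
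Therefore $m=e^{-\alpha\phi}\,dV\,d\mu(w)$ with $\alpha=2-\kappa_0$.
Comparing two flow boxes gives the transformation rule.

In both cases the support of $\mu$ is closed, invariant and non-empty, so it is $T$.
\end{proof}

\section{Random affine structures}
For $s\in\C$, let $\A_s=\C[[w-s]]$.
We identify it with $\A=\C^{\mathbb N}$ by taking coefficients, and we use the product topology.
An element $a$ stands for the formal affine structure whose charts solve $\psi''/\psi'=a$.
An invertible germ $f$ at $s$ induces
\[
f^*:\A_{f(s)}\to\A_s,\qquad f^*a=(a\circ f)f'+f''/f' .
\]
On the first $k$ coefficients, $f^*$ is an affine isomorphism which depends only on the $(k+1)$-jet of $f$.
We thus get a bundle of affine spaces $\A_x$ ($x\in K$) on which holonomy acts.
It is trivialized over the holonomy covering $\widehat L$ of each leaf $L$.
A \emph{test function} is a function in $C_0^\infty(\C^k,\R)$ for some $k$, applied to the first $k$ coefficients.

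Average the affine structures of the flow boxes with a partition of unity evaluated at $x$.
This gives $a_x\in\A_x$, which converges on a disc of fixed radius and depends smoothly on $x$.

Let $(B_t)$ be the Brownian motion with generator $\Delta$ on the leaf of $x$, starting at $x$.
It is defined for all times, since the leaves have bounded geometry.
Let $h_{[t]}$ be the holonomy along it up to time $t$.
Fix a small radius.
Put $t_0=0$, and let $t_{j+1}$ be the first exit time after $t_j$ from the leafwise ball of that radius about $x_j=B_{t_j}$.
Put $h_j=h_{[t_j]}$.

\begin{lemma}\label{lemma:3}
Almost surely, $\|h_{[t]}'\|\to0$ and $h_{[t]}^*a_{B_t}$ converges to an element $a_\infty\in\A_x$.
Let $\nu_x$ be the law of $a_\infty$.
\begin{itemize}
\item[(i)] There is $\beta<1$ with the following property.
For every $\varepsilon>0$ there are $\rho,C>0$, independent of $x$, such that with probability at least $1-\varepsilon$ all $h_j$ and $a_\infty$ are defined on the disc of radius $\rho$ and satisfy there
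\[
|h_j'|\le C\beta^j,\qquad|h_j^*a_{x_j}-a_\infty|\le C\beta^j,\qquad|a_\infty|\le C .
\]
\item[(ii)] $\nu_x$ is weakly continuous in $x\in K$.
\item[(iii)] For bounded continuous $\chi$, the function $y\mapsto\int\chi\,d\nu_y$ is harmonic on $\widehat L$.
It vanishes identically only if $\chi=0$ on $\mathrm{supp}\,\nu_x$.
\end{itemize}
\end{lemma}
\begin{proof}
By (\ref{eq:super}) and Dynkin's formula, $\mathbb E\|h_1'\|^\sigma\le\beta^\sigma$ with $\beta<1$ independent of $x$.
So $(\beta^{-j}\|h_j'\|)^\sigma$ is a positive supermartingale.
With probability at least $1-A^{-\sigma}$, we therefore have $\|h_j'\|\le A\beta^j$ for all $j$.

The holonomy maps $f$ of single steps are defined on a fixed disc, with $|f''/f'|$ uniformly bounded.
On the above event, induction on $j$ shows that $h_j$ is defined and $|h_j'|\le C'A\beta^j$ on a disc of radius $\rho=\rho(A)$.
Indeed, the oscillation of $\log|h_j'|$ on this disc is at most a constant times $\rho A\sum_i\beta^i$, which is less than $1$ for small $\rho$.
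For $t_j\le t\le t_{j+1}$, the difference $h_{[t]}^*a_{B_t}-h_j^*a_{x_j}$ is $h_j'$ times a uniformly bounded function.
This proves the convergence and (i).

The exit distribution of a small ball depends continuously on its center.
So the law of $h_j^*a_{x_j}$ is continuous in $x$ for each $j$.
By (i), these laws converge to $\nu_x$ uniformly in $x$, which gives (ii).

On $\widehat L$, the limit $a_\infty$ depends only on the tail of the path.
By the Markov property, $u(y)=\int\chi\,d\nu_y$ is harmonic, and the martingale $u(B_t)$ converges almost surely to $\chi(a_\infty)$.
This gives (iii).
\end{proof}

By (iii) and the maximum principle, $\mathrm{supp}\,\nu_x$ is invariant under holonomy.

\begin{lemma}\label{lemma:4}
Assume that no $\nu_x$ is a Dirac mass.
Then there are $\rho_0,C>0$ with the following property.
Let $f$ be an invertible germ from the transversal at $x\in K$ to the transversal at $y\in K$ such that $f^*\nu_y=\nu_x$.
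Then $f$ extends injectively to the disc of radius $\rho_0$, and $C^{-1}\le|f'|\le C$ there.
\end{lemma}
\begin{proof}
Center the coordinates at $x$ and $y$, and apply Lemma~\ref{lemma:3}(i) with $\varepsilon=1/3$.
Two sets of measure at least $2/3$ meet.
So there are $a,\tilde a$, both holomorphic and bounded by a fixed constant on a fixed disc, with $f^*\tilde a=a$.
Let $\psi,\tilde\psi$ be their charts, normalized to be tangent to the identity at $0$.
Then
\[
f=\tilde\psi^{-1}\circ(\lambda\psi),\qquad\lambda=f'(0).
\]
It remains to bound $|\lambda|$ from both sides.
By symmetry, a lower bound suffices.

Suppose that $\lambda_j\to0$ for a sequence $(x_j,y_j,f_j)$ with $x_j\to x$.
Then every Taylor coefficient of $f_j$ tends to $0$.
Let $a,b$ be independent with law $\nu_{y_j}$.
By Lemma~\ref{lemma:3}(i), $f_j^*a-f_j^*b=((a-b)\circ f_j)f_j'$ tends to $0$ in probability.
But $f_j^*a$ and $f_j^*b$ are independent with law $\nu_{x_j}$, and $\nu_{x_j}\to\nu_x$.
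Hence $\nu_x$ is a Dirac mass, a contradiction.
\end{proof}

\section{$L^2$-estimate}
In a flow box, put $u_\chi(z,s)=\int\chi\,d\nu_{(z,s)}$ for a test function $\chi$.
This section proves the following.

\begin{proposition}\label{proposition:1}
For all test functions $\chi,\chi'$, we have $\partial\overline\partial u_\chi=0$ and $\partial u_\chi\wedge\partial u_{\chi'}=0$ on every plaque of $K$.
\end{proposition}

We may assume that $\chi,\chi'\in C_0^\infty(\C^k)$ with the same $k$.
Indeed, a test function of fewer coefficients is a bounded pointwise limit of such functions, and the corresponding harmonic functions converge with their derivatives.

Let $J\to K$ be the bundle whose fiber over $(z,s)$ consists of the $(k+1)$-jets
\[
g(\zeta)=s+\lambda(\zeta+c_2\zeta^2+\dots+c_{k+1}\zeta^{k+1}),\qquad\lambda\ne0,
\]
of parametrizations of the transversal.
Fixing $g$ and moving $z$ defines a lamination of $J$ whose leaves cover those of $K$.
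A holonomy map $h$ replaces $\lambda$ by $h'(s)\lambda$, and it adds to $c_j$ a function of $s,\lambda,c_2,\dots,c_{j-1}$.
By Lemma~\ref{lemma:2}, the transverse measure
\[
|\lambda|^{-2-\alpha}\,d\mu(s)\,d\lambda\,dc_2\cdots dc_{k+1}
\]
is invariant, where $d\lambda$ and $dc_j$ denote area.
Let $M$ be its product with $dV$.
The measure $M$ has full support.
By invariance, Stokes' formula holds for compactly supported leafwise forms, and the leafwise heat semigroup $P_t$ is symmetric with respect to $M$.

There are compactly supported functions $0\le\eta_j\le1$ on $J$ with $\eta_j\to1$ and $\sup|d\eta_j|\to0$.
To see this, put a smooth hermitian metric on the bundle of $(k+1)$-jets of transverse functions, which is flat along the leaves.
Composition with $g$ is a linear isomorphism $\ell_g$ from a fiber of this bundle to a fixed vector space.
With Hilbert--Schmidt norms, $\log(\|\ell_g\|^2+\|\ell_g^{-1}\|^2)$ is proper on $J$ and has bounded leafwise gradient.
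We take cut-offs of this function.

Define on $J$
\[
r=\|g'(0)\|=|\lambda|e^{-\phi},\qquad u(x,g)=\int\chi(g^*a)\,d\nu_x(a).
\]
The function $u$ is bounded, continuous and leafwise harmonic.
By elliptic estimates, its leafwise derivatives are continuous on $J$.
For $g(\zeta)=s+\zeta$ it equals $u_\chi$.
Put $\|f\|_\varepsilon^2=\int|f|^2r^{2\varepsilon}dM$.

\begin{lemma}\label{lemma:5}
There is a constant $C$ such that $\|du\|_\varepsilon^2\le C/\varepsilon$ for $0<\varepsilon\le\sigma/2$.
\end{lemma}
\begin{proof}
Take a smooth function $\tau$ which equals $1$ on $(0,1/2]$ and $0$ on $[1,\infty)$.
Put
\[
F(x,g)=\tau(r)\,\chi(g^*a_x),\qquad Q=\{r\le1,\ g^*a_x\in\mathrm{supp}\,\chi\}.
\]
Recall that $g^*a_x=g''/g'+(a_x\circ g)g'$.
On $Q$, the number $\lambda$ is bounded, and this formula bounds $c_2,\dots,c_{k+1}$ successively.
Only the second term varies along a plaque, and its leafwise derivatives are $O(|\lambda|)$ on $Q$.
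Hence $|dF|+|\Delta F|\le Cr\,1_Q$.
Since $\alpha\le2$,
\begin{equation}\label{eq:F}
\|dF\|_\varepsilon^2+\|\Delta F\|_\varepsilon^2\le C\int_0^1r^{1-\alpha+2\varepsilon}dr\le C/\varepsilon .
\end{equation}

By (\ref{eq:super}), $P_tr^\kappa\le e^{-ct}r^\kappa$ for $\sigma\le\kappa\le2\sigma$.
The Cauchy--Schwarz inequality gives $|P_tf|^2\le e^{-ct}r^\sigma P_t(f^2r^{-\sigma})$.
By the symmetry of $P_t$,
\begin{equation}\label{eq:gap}
\|P_tf\|_\varepsilon^2\le e^{-ct}\int f^2r^{-\sigma}P_t(r^{\sigma+2\varepsilon})\,dM\le e^{-2ct}\|f\|_\varepsilon^2 .
\end{equation}
Lemma~\ref{lemma:3} shows that $P_tF\to u$ pointwise.
So $v=u-F$ is the pointwise limit of $\int_0^tP_{t'}\Delta F\,dt'$.
By (\ref{eq:F}), (\ref{eq:gap}) and Fatou's lemma, $\|v\|_\varepsilon^2\le C/\varepsilon$.

We have $\Delta v=-\Delta F$.
For compactly supported $\eta$, integration by parts gives
\[
\int\eta^2|dv|^2dM\le C\int\big(|d\eta|^2v^2+\eta^2|v||\Delta F|\big)dM .
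\]
Take $\eta=r^\varepsilon\eta_j$, note that $|dr^\varepsilon|\le C\varepsilon r^\varepsilon$, and let $j\to\infty$.
We get $\|dv\|_\varepsilon^2\le C/\varepsilon$.
Together with (\ref{eq:F}), this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:1}]
Put $\gamma=i\partial\overline\partial u$.
This form is primitive, because $u$ is harmonic and $\omega$ is K\"ahler.
So $|\gamma|^2dV$ is a constant multiple of
\[
\gamma\wedge\gamma\wedge\omega^{n-3}=d\big(i\overline\partial u\wedge\gamma\wedge\omega^{n-3}\big).
\]
Multiply by $\eta^2$, and apply Stokes' formula and the Cauchy--Schwarz inequality.
This gives
\begin{equation}\label{eq:stokes}
\int\eta^2|\gamma|^2dM\le C\int|d\eta|^2|du|^2dM .
\end{equation}
With $\eta=r^\varepsilon\eta_j$ and $j\to\infty$, Lemma~\ref{lemma:5} yields
\[
\|\gamma\|_\varepsilon^2\le C\varepsilon^2\|du\|_\varepsilon^2\le C\varepsilon .
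\]
Letting $\varepsilon\to0$, we find $\gamma=0$ almost everywhere.
By continuity, $\gamma=0$ everywhere.

Next let $u'$ be the function associated with $\chi'$, and put $\gamma=\partial u'\wedge\partial u$.
By the first part, $\partial u$ and $\gamma$ are closed.
Now $|\gamma|^2dV$ is a constant multiple of
\[
\gamma\wedge\overline\gamma\wedge\omega^{n-3}=d\big(u'\,\partial u\wedge\overline\gamma\wedge\omega^{n-3}\big),
\]
where the term containing $\overline\partial u'$ vanishes by its bidegree.
As $u'$ is bounded, (\ref{eq:stokes}) holds for this $\gamma$ too.
Hence $\gamma=0$.
\end{proof}

\section{Transverse symmetries and compact level sets}
Let $\Phi$ be a map from $P$ to the probability measures on $\A$, and put $\Phi^\chi(z)=\int\chi\,d\Phi(z)$.
We call $\Phi$ \emph{admissible} if the functions $\Phi^\chi$ are pluriharmonic and $\partial\Phi^\chi\wedge\partial\Phi^{\chi'}=0$ for all test functions.
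Convergence of admissible maps means locally uniform convergence of each $\Phi^\chi$.

For $s\in T$, put $\Phi_s(z)=\nu_{(z,s)}$.
Let $f$ be an invertible germ at $s$ with $f(s)\in T$.
Then $f^*\Phi_{f(s)}$ is admissible by Proposition~\ref{proposition:1}.
By Lemma~\ref{lemma:3}(ii), it depends continuously on $s$ and on the Taylor coefficients of $f$.

A point $z_0$ is \emph{regular} for $\Phi$ if there are test functions $\chi_1,\chi_2$ such that $\partial\Phi^{\chi_2}(z_0)\ne0$ and the holomorphic function
\[
R_\Phi=\partial\Phi^{\chi_1}/\partial\Phi^{\chi_2}
\]
satisfies $dR_\Phi(z_0)\ne0$.
A point $(z,s)\in K$ is regular if $z$ is regular for $\Phi_s$.
This is an open condition which does not depend on the flow box.

\begin{lemma}\label{lemma:6}
If $K$ has no regular point, then $\F$ has a transverse affine structure on a neighborhood of $K$.
\end{lemma}
\begin{proof}
On each $\widehat L$, all forms $\partial u_\chi$ are constant multiples of a single form.
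So the functions $u_\chi$ span a real vector space of dimension at most $3$.
By Lemma~\ref{lemma:3}(iii), $\mathrm{supp}\,\nu_x$ has at most $3$ points.
Their number is lower semicontinuous and constant on leaves, hence constant by minimality.
Their arithmetic mean $b_x\in\A_x$ is therefore continuous in $x$ and invariant under holonomy.

Let $x=(z,s_0)$, and choose a path as in Lemma~\ref{lemma:3}(i).
Let $s\in T$ with $|s-s_0|<\rho$.
At $s$, the series $h_j^*a_{x_j}-b_{(z,s)}$ has the form $(e_j\circ h_j)h_j'$, where each coefficient of $e_j$ is bounded in $j$.
So it tends to $0$.
Thus $b_{(z,s)}$ is the Taylor series at $s$ of the single holomorphic function $a_\infty$.
Hence $b$ is a section over $K$ of the sheaf of transverse affine structures.
Such a section extends to a neighborhood of $K$.
\end{proof}

In the rest of this section, we assume that $K$ has a regular point.
By minimality, every leaf has one.
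So $\nu$ is non-constant on every open subset of a leaf.
In particular no $\nu_x$ is a Dirac mass, and Lemma~\ref{lemma:4} applies.
The non-regular points of a plaque lie in a proper analytic subset, so the regular points of a plaque form a connected open set.

Fix a regular point $(z_0,s_0)$ and corresponding test functions $\chi_1,\chi_2$.
Choose linear functions $z'=(z_2,\dots,z_{n-1})$ which complete $R_{\Phi_{s_0}}$ to a chart at $z_0$.
Let $\mathcal O$ be a small open neighborhood of $\Phi_{s_0}$ among the admissible maps, defined by conditions on $\Phi^{\chi_1}$ and $\Phi^{\chi_2}$ only.
Then there are a ball $P_0\ni z_0$ and a polydisc $E\times E'$ such that, for every $\Phi\in\mathcal O$, the map $(R_\Phi,z')$ is a biholomorphism from a neighborhood of $P_0$ onto $E\times E'$.

The forms $\partial\Phi^{\chi_i}$ are closed, so $dR_\Phi\wedge\partial\Phi^{\chi_2}=0$.
Hence on this neighborhood
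\[
\Phi=\Psi_\Phi\circ R_\Phi ,
\]
where $\Psi_\Phi$ is defined on the disc $E$, each $\Psi_\Phi^\chi$ is harmonic, and $\Psi_\Phi$ depends continuously on $\Phi$.
We write $\Phi\sim\Phi'$ if $\Psi_\Phi=\Psi_{\Phi'}$.
This is a closed equivalence relation on $\mathcal O$.

\begin{lemma}\label{lemma:7}
Let $\Phi,\Phi'\in\mathcal O$.
\begin{itemize}
\item[(i)] If $\Phi\sim\Phi'$, then $\Phi'=\Phi\circ q$ on $P_0$ for a holomorphic map $q$, and $q\to\id$ when $\Phi,\Phi'\to\Phi_{s_0}$.
\item[(ii)] Let $p,p'$ be holomorphic maps from a connected manifold to $P_0$.
If $\Phi\circ p=\Phi'\circ p'$ and this map is not constant, then $\Phi\sim\Phi'$.
\end{itemize}
\end{lemma}
\begin{proof}
For (i), take $q=(R_\Phi,z')^{-1}\circ(R_{\Phi'},z')$.
In (ii), we have $p^*\partial\Phi^{\chi_i}=p'^*\partial\Phi'^{\chi_i}$ for $i=1,2$.
For $i=2$ this form is not identically zero, since $\Phi\circ p$ is not constant.
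So $R_\Phi\circ p=R_{\Phi'}\circ p'$.
This function is not constant, hence its image is open.
The maps $\Psi_\Phi$ and $\Psi_{\Phi'}$ agree on this image, and so on $E$.
\end{proof}

We shrink $\mathcal O$ so that $q(z_0)\in P_0$ in (i).
Choose $k$ such that $\chi_1,\chi_2$ depend only on the first $k$ coefficients.
Call a germ $f$ at $s\in T$ with $f(s)\in T$ \emph{small} if its $(k+1)$-jet lies in a fixed neighborhood of the jet of the identity at $s_0$.
We choose this neighborhood so that $\Phi_s$, $\Phi_{f(s)}$ and $f^*\Phi_{f(s)}$ belong to $\mathcal O$.
A \emph{symmetry} at $s$ is a small germ such that
\[
f^*\Phi_{f(s)}\sim\Phi_s .
\]
A small germ which is a limit of symmetries is a symmetry.
So is a small germ which is a composition $f_1\circ f$ of two symmetries.
Indeed, Lemma~\ref{lemma:7}(i) gives $f_1^*\Phi_{f_1(f(s))}=\Phi_{f(s)}\circ q$.
Applying $f^*$ and Lemma~\ref{lemma:7}(ii), we get $(f_1\circ f)^*\Phi_{f_1(f(s))}\sim f^*\Phi_{f(s)}\sim\Phi_s$.

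Let $\g_{s_0}$ be the set of germs at $s_0$ of holomorphic vector fields $\xi$ such that $\exp(t\xi)$ is a symmetry at $s$ for all $(t,s)\in\R\times T$ near $(0,s_0)$.
By Lemma~\ref{lemma:7}, this means that $f_t=\exp(t\xi)$ locally preserves $T$ and
\[
f_t^*\Phi_{f_t(s)}=\Phi_s\circ q_{t,s}
\]
near $z_0$, with holomorphic maps $q_{t,s}$ tending to $\id$ as $(t,s)\to(0,s_0)$.
This condition does not involve $\chi_1,\chi_2$, and it is preserved by changes of flow box.
By Lemma~\ref{lemma:7} again, it does not change when $z_0$ moves in $P_0$.
By connectedness, it is the same for all regular points of the plaque.
Therefore the sets $\g_s$ are well defined and invariant under holonomy.

The last part of the next proof adapts an argument of H.~Cartan \cite{Car} on transformation groups.

\begin{lemma}\label{lemma:8}
The sets $\g_s$ are finite-dimensional real Lie algebras.
A basis of $\g_{s_0}$ gives a basis of $\g_s$ for all $s\in T$ near $s_0$.

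Suppose that $f_j\ne\id$ converge to $\id$ on a disc about $s_0$, and that $f_j$ and $f_j^{-1}$ are symmetries at all points of $T$ in a fixed neighborhood of $s_0$.
Then $\g_{s_0}\ne0$.
\end{lemma}
\begin{proof}
Let $f_j^{\pm1}\to\id$ be symmetries as in the statement.
Suppose that $(f_j-\id)/\varepsilon_j\to\xi$ uniformly near $s_0$ for some $\varepsilon_j\downarrow0$.
For small $t$, the iterates $f_j^m$ with $|m|\le|t|/\varepsilon_j+1$ stay close to $\id$ near $s_0$, so they are symmetries.
Since $f_j^{[t/\varepsilon_j]}\to\exp(t\xi)$, we get $\xi\in\g_{s_0}$.
Applying this to products and commutators of flows, we see that $\g_{s_0}$ is a Lie algebra.

Let $\xi\in\g_{s_0}$ have leading term $b(w-s_0)^m\partial/\partial w$ with $b\ne0$ and $m\ge k+2$.
Then $f=\exp(t\xi)$ fixes $s_0$, and $f^*$ fixes the first $k$ coefficients.
So $f^*\Phi_{s_0}$ and $\Phi_{s_0}$ have the same $R$ and the same $\Psi$.
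Hence $f^*$ preserves $\nu_{(z_0,s_0)}$.
But $f^*$ translates the coefficient of $(w-s_0)^{m-2}$ by $m(m-1)bt$, and no probability measure on $\C$ is invariant under a non-zero translation.
Thus an element of $\g_{s_0}$ is determined by its $(k+1)$-jet, and $\g_{s_0}$ has finite dimension.

A basis of $\g_{s_0}$ gives independent elements of $\g_s$ for $s$ near $s_0$.
So $\dim\g_s$ is lower semicontinuous.
It is constant on leaves, hence constant by minimality.

We prove the last assertion.
Let $D_0$ be a small disc about $s_0$, of radius less than $\rho_0/2$.
Put $\varepsilon_j=\sup_{D_0}|f_j-\id|$.
After passing to a subsequence, $(f_j-\id)/\varepsilon_j$ converges locally uniformly on $D_0$ to some $\xi\in\g_{s_0}$.

Suppose that $\xi=0$, and put $m_j=\lceil1/\varepsilon_j\rceil$.
The iterates $f_j^m$ with $0\le m\le m_j$ tend to $\id$ on $\frac12D_0$, uniformly in $m$.
They are symmetries at $s_0$.
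By Lemma~\ref{lemma:7}(i) and Lemma~\ref{lemma:4}, they extend to $2D_0$ with a uniform bound.
By Vitali's theorem, they tend to $\id$ on $\frac32D_0$, uniformly in $m$.
For $w\in D_0$, it follows that
\[
f_j^{m_j}(w)-w=\sum_{m<m_j}\big(f_j^m(f_j(w))-f_j^m(w)\big)=(1+o(1))\,m_j\,(f_j(w)-w).
\]
The left side tends to $0$ uniformly, while the supremum of the modulus of the right side tends to $1$.
Hence $\xi\ne0$.
\end{proof}

\begin{lemma}\label{lemma:9}
If $\g_{s_0}=0$, then (b) of Theorem~\ref{theorem:2} holds.
\end{lemma}
\begin{proof}
Let $L$ be the leaf of $x_0=(z_0,s_0)$.
Continue $\Phi_{s_0}$ to $\widehat L$ by holonomy, and put $U=(\Phi_{s_0}^{\chi_1},\Phi_{s_0}^{\chi_2}):\widehat L\to\R^2$.
Near $z_0$, this map has rank $2$ wherever $R_{\Phi_{s_0}}\notin\R$.
By Sard's theorem, we may move $z_0$ so that $U(x_0)$ is a regular value.
Let $G$ be the component of $U^{-1}(U(x_0))$ through $x_0$.
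By Proposition~\ref{proposition:1}, $G$ is a closed complex hypersurface of $\widehat L$ with tangent bundle $\ker\partial\Phi_{s_0}^{\chi_2}$, and $\Phi_{s_0}$ is constant on $G$.

\emph{Step 1: a product neighborhood.}
For $y\in\widehat L$, let $h_y$ be the holonomy germ from $x_0$ to $y$.
If $y\in G$, then $h_y^*\nu_y=\nu_{x_0}$, so Lemma~\ref{lemma:4} applies to $h_y$.
Let $W$ be the $\eta$-neighborhood of $G$ in $\widehat L$, where $\eta$ is small.
All $h_y$ with $y\in W$ extend to a fixed small disc $D_0$ about $s_0$, with uniform bounds on $|h_y'|^{\pm1}$.
Using a smooth family of transverse discs, we obtain a local diffeomorphism
\[
\iota:W\times D_0\to X,\qquad\iota(y,s)=h_y(s).
\]
It maps each $W_s=W\times\{s\}$ into a leaf, which lies in $K$ exactly when $s\in T$.
We pull back the complex structure by $\iota$.
Then the projection to $D_0$ is holomorphic.

For $s\in T\cap D_0$, the formula $h_y^*\nu_{\iota(y,s)}$ continues $\Phi_s$ to a map $\widehat\Phi_s$ on $W_s$.
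Put $U_s=(\widehat\Phi_s^{\chi_1},\widehat\Phi_s^{\chi_2})$.
The maps $h_y$ form a normal family, and $\nu$ is continuous on the compact set $K$.
So, if $\eta$ and $D_0$ are small, every $U_s$ takes its values in a prescribed small ball about $U(x_0)$.

Let $S\subset P_0$ be a small complex disc through $z_0$ transverse to $G$.
For $s$ near $s_0$, the restriction of $(\Phi_s^{\chi_1},\Phi_s^{\chi_2})$ to $S$ is a real analytic diffeomorphism onto a set which contains a fixed ball about $U(x_0)$.
Composing $U_s$ with its inverse, we get a real analytic map $p_s:W_s\to S$.
Near $z_0$ it is the projection along the fibers of $R_{\Phi_s}$.
Since $W_s$ is connected, analytic continuation shows that
\begin{equation}\label{eq:factor}
p_s\text{ is holomorphic and }\widehat\Phi_s=\Phi_s\circ p_s\text{ on all of }W_s .
\end{equation}

\emph{Step 2: $G$ is compact.}
Suppose that $y_j\in G$ leaves every compact subset of $\widehat L$.
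Passing to a subsequence, we may assume that the images of $y_j$ converge in a flow box $P'\times D'$, and that the maps $H_j=h_{y_j}:D_0\to D'$ converge to an injective map.
If $H_i=H_j$, then $y_i$ and $y_j$ lie in the same plaque of $\widehat L$.
So we may also assume that the $H_j$ are distinct.

Put $f_j=H_j^{-1}\circ H_{j+1}$.
Near $s_0$, the maps $f_j^{\pm1}$ preserve $T$, differ from $\id$ and converge to $\id$.
By (\ref{eq:factor}), there is a ball $P''\subset P'$ such that, for large $j$ and for $s\in T$ in a fixed neighborhood of $s_0$,
\[
H_j^*\nu_{(\,\cdot\,,H_j(s))}=\Phi_s\circ p_{j,s}\quad\text{on }P'',
\]
with holomorphic maps $p_{j,s}:P''\to S$.
Since $H_{j+1}=H_j\circ f_j$, we get
\[
\Phi_s\circ p_{j+1,s}=\big(f_j^*\Phi_{f_j(s)}\big)\circ p_{j,f_j(s)} .
\]
This map is not constant.
By Lemma~\ref{lemma:7}(ii), $f_j$ is a symmetry at $s$.
The same argument applies to $f_j^{-1}$.
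Lemma~\ref{lemma:8} now gives $\g_{s_0}\ne0$, a contradiction.

\emph{Step 3: deformations of $G$.}
The normal bundle $N_G$ of $G$ in $W\times D_0$ is an extension of two trivial line bundles, so $h^0(G,N_G)\le2$.
Let $Z$ be the germ at $G$ of the Douady space of $W\times D_0$.
Its tangent space is $H^0(G,N_G)$ (see \cite{Dou}).
The projection to $D_0$ is constant on each member of $Z$, so it defines a holomorphic function $w$ on $Z_{\mathrm{red}}$.

Near the compact set $G$, the maps $p_s$ converge in $C^1$ to the submersion $p_{s_0}$ as $s\to s_0$ in $T$.
Their fibers give one-parameter families of compact complex submanifolds close to $G$.
As $s_0$ is not isolated in $T$, every neighborhood of $G$ in $Z$ meets infinitely many fibers of $w$ in sets of positive dimension.
This is impossible if $\dim Z\le1$.

Hence $Z$ is smooth of dimension $2$.
Then $h^0(G,N_G)=2$, and the sections of $N_G$ trivialize it.
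So the evaluation map of the universal family is a local biholomorphism along $G$.
We take for $Y$ the universal family over a small bidisc in $Z$.
\end{proof}

\section{Proofs of the main results}
\begin{proof}[Proof of Theorem~\ref{theorem:2}]
If $K$ has no regular point, then (a) holds by Lemma~\ref{lemma:6}.
If it has one and $\g_s=0$, then (b) holds by Lemma~\ref{lemma:9}.

In the remaining case, the complex spans of the $\g_s$ form a locally constant system of non-zero finite-dimensional Lie algebras of transverse vector fields along $K$.
By (\ref{eq:discrete}), they have no common zero on $K$.
By Lie's classification, each of them is spanned in a suitable coordinate $w$ by the first one, two or three of the fields
\[
\partial/\partial w,\qquad w\,\partial/\partial w,\qquad w^2\partial/\partial w .
\]
This coordinate is unique up to a M\"obius map.
We get a section over $K$ of the sheaf of transverse projective structures.
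It extends to a neighborhood of $K$, so (a) holds.
\end{proof}

Corollary~\ref{corollary:3} follows, because a real analytic Levi foliation extends to a holomorphic foliation of a neighborhood.

From now on, $X$ is projective and $K$ is a minimal set without invariant measure.
The operator $d$ is that of $X$.

\begin{lemma}\label{lemma:10}
Every meromorphic function on a connected neighborhood $V$ of $K$ is algebraic over $\C(X)$.
\end{lemma}
\begin{proof}
We use Andreotti's theorem \cite{And}.
It states that any $n+1$ meromorphic functions on $V$ are algebraically dependent if there is a non-empty open set $V'\Subset V$ with the following property:
every $p\in\partial V'$ has arbitrarily small neighborhoods $B$ such that $p$ is interior to the holomorphic hull of $B\cap V'$ in $B$.

Take $V'=\{\delta<\varepsilon\}$ with $\varepsilon$ small, and let $p\in\partial V'$.
Choose a plaque of $K$ with $\delta_s(p)=\varepsilon$.
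Near $p$, the set $V'$ contains $\{\delta_s<\varepsilon\}$.
By (\ref{eq:dist}), in the coordinates $(z,\log(w-s))$ the function $\log\delta_s$ is $O(\varepsilon)$-close in $C^2$ to $\log|w-s|-\phi(z,s)$.
Since $\Delta\phi$ has a positive lower bound on $K$, the Levi form of $\{\delta_s<\varepsilon\}$ has a negative eigenvalue at $p$.
The required property follows from Hartogs' theorem.
\end{proof}

Choose a rational $1$-form $\theta_0$ defining $\F$, and a rational vector field $v$ with $\theta_0(v)=1$.
Put $\theta_1=L_v\theta_0$ and $\theta_2=L_v\theta_1$, where $L_v$ is the Lie derivative.
Let $w$ be a local submersion defining $\F$, and put $b=v(v(w))/v(w)$.
Then
\[
\theta_0=\frac{dw}{v(w)},\qquad\theta_1=d\log v(w)-b\,\theta_0,\qquad\theta_2=db-v(b)\theta_0-b\,\theta_1 .
\]
Differentiating, we find $d\theta_0=\theta_0\wedge\theta_1$, $d\theta_1=\theta_0\wedge\theta_2$, and
\begin{align}
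d(\theta_1+b\,\theta_0)&=0,\label{eq:affine}\\
d(\theta_2+\Sigma\,\theta_0)&=\theta_1\wedge(\theta_2+\Sigma\,\theta_0),\label{eq:proj}
\end{align}
where $\Sigma=v(b)-b^2/2$ is the Schwarzian derivative of $w$ along $v$.
The function $b$ is unchanged by affine changes of $w$, and $\Sigma$ is unchanged by M\"obius changes.

We regard (\ref{eq:affine}) and (\ref{eq:proj}) as inhomogeneous linear differential equations for $b$ and $\Sigma$, with coefficients in $\C(X)$.
If one of them has a solution algebraic over $\C(X)$, then the mean of its conjugates is a rational solution.

\begin{proof}[Proof of Theorem~\ref{theorem:1}]
Apply Theorem~\ref{theorem:2}.
In case (a), the projective charts define a meromorphic solution $\Sigma$ of (\ref{eq:proj}) near $K$.
It is algebraic by Lemma~\ref{lemma:10}, so there is a rational solution $\Sigma_0$.
The forms $\theta_0,\theta_1,\theta_2+\Sigma_0\theta_0$ show that $\F$ is transversely projective.

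In case (b), an open subset of $X$ is covered by algebraic subvarieties of dimension $n-2$ tangent to $\F$.
By Section~2.3 of \cite{LPT2}, we can write $\F=\pi^*\mathcal H$ for a dominant rational map $\pi:X\dashrightarrow X'$ and a foliation $\mathcal H$ on $X'$, such that no algebraic subvariety of positive dimension through a very general point of $X'$ is tangent to $\mathcal H$.
So $\pi$ contracts those of our subvarieties which pass through very general points.
Hence $\dim X'\le2$.
If $\dim X'=1$, all leaves are algebraic, which contradicts (\ref{eq:discrete}).
\end{proof}

\begin{lemma}\label{lemma:11}
Equation (\ref{eq:affine}) has no solution algebraic over $\C(X)$.
Consequently, $K$ has a regular point.
\end{lemma}
\begin{proof}
Otherwise there is a rational solution $b$.
Then $\nabla\theta_0=-(\theta_1+b\,\theta_0)\otimes\theta_0$ defines a flat meromorphic connection on $N^*$.
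In the frame $dw$ of a flow box, its connection form is closed and is a multiple of $dw$, so it depends only on $w$.
By (\ref{eq:discrete}), its polar set $\Pi$ is disjoint from $K$.

The class $c_1(N)$ vanishes in $H^2(X\setminus\Pi,\R)$.
So it is a real combination of the classes of the components of $\Pi$.
By the $\partial\overline\partial$-lemma, $N$ has a metric of zero curvature on $X\setminus\Pi$.
Comparing it with the metric of Lemma~\ref{lemma:1}, we get a smooth function near $K$ whose leafwise Laplacian is positive on $K$.
This is impossible at a point where it attains its maximum on $K$.

The second assertion now follows from Lemmas~\ref{lemma:6} and \ref{lemma:10}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary:1}]
By Theorem~D of \cite{LPT1}, a transversely projective foliation on a projective manifold has one of the following properties.
It is defined by a closed rational $1$-form after a generically finite base change; or it is a rational pull-back of a Riccati foliation on a ruled surface; or it is a rational pull-back of the Riccati foliation of a tautological flat ${\bf P}^1$-bundle over a polydisc Shimura modular orbifold.
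In the first case, $q\theta_0$ is closed for some algebraic function $q\neq0$.
Then $b=v(q)/q$ solves (\ref{eq:affine}), which Lemma~\ref{lemma:11} excludes.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary:2}]
Write the given metric as $\|\partial/\partial w\|_1=e^{-\phi_1}$, so that $\Theta=2i\partial\overline\partial\phi_1$ along the leaves.
Suppose that $\Theta$ has two positive eigenvalues at every point of $K$, and that $K$ has no invariant measure.
By Lemma~\ref{lemma:11}, $K$ has a regular point, so Lemma~\ref{lemma:4} applies.

Fix $x\in K$.
The set of pairs $(y,f)$ with $f^*\nu_y=\nu_x$ is compact by Lemmas~\ref{lemma:3}(ii) and \ref{lemma:4}.
Choose a pair at which $\|f'\|_1$ is minimal.
On the plaque of $y$, write each $u_\chi$ as the real part of a holomorphic function $F_\chi$, and choose $\chi_0$ with $F_{\chi_0}$ non-constant.
By Proposition~\ref{proposition:1}, $dF_\chi\wedge dF_{\chi_0}=0$ on the plaque.
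So $\nu$ is constant on the germ at $y$ of the hypersurface $\{F_{\chi_0}=F_{\chi_0}(y)\}$.

Along the plaque, $\|f'\|_1$ is a constant multiple of $e^{-\phi_1}$.
Hence the restriction of $\phi_1$ to this hypersurface has a local maximum at $y$.
But $\phi_1$ is strictly plurisubharmonic on a germ of complex surface through $y$ in the plaque, and this surface meets the hypersurface in a set of positive dimension.
This contradicts the maximum principle and proves the first assertion.

If $\Theta$ were positive definite on $K$, the first assertion would give an invariant measure $\mu_0$.
Stokes' formula would then give $\int_K\Delta\phi_1\,dV\,d\mu_0=0$, although $\Delta\phi_1>0$.
\end{proof}

\end{document}
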